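\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cS}{\mathcal S}

\title[Viscous systems with large and non-integrable data]{Viscous systems of conservation laws with large and non-integrable initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the large-time behaviour in $L^2$ of finite-energy solutions to one-dimensional hyperbolic--parabolic systems of conservation laws, without assuming that the data are small or integrable. The results apply to the compressible Navier--Stokes equations with arbitrarily large $H^1$ data. The solution splits into decoupled Burgers or heat waves, one for each characteristic field, up to an error which is negligible with respect to the decay rate of these waves. For integrable data this removes the smallness assumption from the theorem of Liu and Kawashima on convergence to diffusion waves. For data behaving like $|x|^{-\gamma}$, $\frac12<\gamma<1$, it shows that the enhanced dissipation known for scalar equations also takes place in gas dynamics: sound waves decay faster than linear theory predicts and approach inviscid self-similar profiles. The proof bounds the primitive of each genuinely nonlinear wave between two solutions of viscous Hamilton--Jacobi equations, uniformly in space and time, by means of an interaction estimate that uses only the energy.
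\end{abstract}

\keywords{Hyperbolic--parabolic systems, compressible Navier--Stokes equations, large data, non-integrable data, diffusion waves, enhanced dissipation}
\subjclass[2020]{35B40, 35L65, 35Q30, 76N10}

\maketitle

\section{Introduction and main results}

We describe, for large times, the solutions of the system
\begin{equation}\label{eq.main}
U_t+f(U)_x=(B(U)U_x)_x\quad\text{in }Q:=(0,\infty)\times\rr,\qquad U(0)=U_0\in H^1(\rr;\rr^n).
\end{equation}
Here $f$ and $B$ are smooth in an open set $\mathcal O\subset\rr^n$ containing $0$, $f(0)=0$, and the matrix $B$ may be singular. We assume that $f'(0)$ has real eigenvalues $\lambda_1<\dots<\lambda_n$, with left and right eigenvectors such that $l_ir_j=\delta_{ij}$, and that
\[
\mu_i:=l_iB(0)r_i>0\qquad\text{for every }i .
\]
We set $b_i:=l_if''(0)(r_i,r_i)$ and orient $r_i$ so that $b_i\ge0$. We write $u_i:=l_iU$ and $|U|^2:=\sum_iu_i^2$. The norm and the scalar product of $L^2(\rr)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

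The main example is the Navier--Stokes system for an ideal gas in Lagrangian coordinates,
\begin{equation}\label{NS}
\mathsf v_t=\mathsf u_x,\qquad
\mathsf u_t+\mathsf p_x=\Big(\frac{\bar\mu\mathsf u_x}{\mathsf v}\Big)_x,\qquad
\Big(c_v\mathsf T+\frac{\mathsf u^2}2\Big)_t+(\mathsf p\mathsf u)_x=\Big(\frac{\bar\kappa\mathsf T_x+\bar\mu\mathsf u\mathsf u_x}{\mathsf v}\Big)_x,
\end{equation}
where $\mathsf p=\mathsf R\mathsf T/\mathsf v$, the constants $\bar\mu,\bar\kappa,c_v,\mathsf R$ are positive, and $U=(\mathsf v-1,\mathsf u,c_v(\mathsf T-1)+\mathsf u^2/2)$. With $c_p:=c_v+\mathsf R$,
\[
\lambda_3=-\lambda_1=\sqrt{\frac{\mathsf Rc_p}{c_v}},\quad\lambda_2=0,\qquad
\mu_1=\mu_3=\frac12\Big(\bar\mu+\frac{\mathsf R\bar\kappa}{c_vc_p}\Big),\quad\mu_2=\frac{\bar\kappa}{c_p},
\]
and $b_1,b_3>0$, $b_2=0$.

\subsection{Precedents}
For small and integrable data, Liu \cite{Liu}, Chern and Liu \cite{ChernLiu} and Kawashima \cite{Kaw87} proved that the solution approaches a sum of \emph{diffusion waves}. These are the source-type solutions of
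\begin{equation}\label{decoupled}
\partial_t\theta_i+\lambda_i\partial_x\theta_i+b_i\theta_i\partial_x\theta_i=\mu_i\partial_{xx}\theta_i,\qquad i=1,\dots,n .
\end{equation}
Estimates in $L^p$ and pointwise estimates were given in \cite{Zeng,LiuZeng}. In these works the quadratic terms are treated as a perturbation, which requires the masses to be small.

For large data, global existence for \eqref{NS} goes back to Kazhikhov and Shelukhin \cite{KS}. Bounds uniform in time, and convergence to the constant state in $L^p$ for $p>2$, are due to Kanel' \cite{Kanel} for barotropic flow, and to Jiang \cite{Jiang} and Li and Liang \cite{LiLiang} for \eqref{NS}. These results give neither a rate nor a profile.

Non-integrable data have been studied for scalar equations. Ghoul, Masmoudi and Pacherie \cite{GMP1,GMP2} found that solutions of Burgers-type equations with tails $|x|^{-\gamma}$, $\gamma<1$, decay faster than those of the heat equation. De Nitti, Ignat and Quir\'os \cite{DIQ} obtained the rates and profiles for $u_t-u_{xx}+(|u|^{q-1}u)_x=0$, for all $q>1$ and $0<\gamma\le1$. Their arguments rest on the comparison principle and on one-sided estimates, which are not available for systems. We know of no earlier identification of the asymptotic profile for \eqref{NS} with general large data, or with non-integrable data.

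\subsection{Heuristics and scope of the results}
In the equation for $u_i$, the self-interaction $b_iu_i\partial_xu_i$ is as strong as diffusion when the mass is of order one, and much stronger when the mass is infinite. It must therefore be kept. Every other quadratic term contains a factor $u_j$ with $j\ne i$. This wave crosses the $i$-th one with nonzero relative speed, so that the integral of $u_j^2$ along an $i$-characteristic should be bounded by the energy. Such a term changes the \emph{primitive} of $u_i$ by a bounded amount, however long the time interval is.

This suggests that \eqref{decoupled} governs every solution of finite energy. We prove that it does, in the $L^2$ norm. For power tails, finite energy means $\gamma>\frac12$. We do not treat the range $0<\gamma\le\frac12$, nor convergence in $L^\infty$ at the sharp rate.

\subsection{Main results}

\begin{definition}\label{def.fe}
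A distributional solution of \eqref{eq.main} has \emph{finite energy} if it takes values in a compact subset of $\mathcal O$,
\[
U\in L^\infty(0,\infty;H^1(\rr)),\qquad U_x\in L^2(Q),
\]
and $t\mapsto\int_\rr\mathcal H(U(t))\,dx$ is nonincreasing for some smooth function $\mathcal H(U)=\frac12|U|^2+O(|U|^3)$.
\end{definition}

The function $\mathcal H$ is provided by a strictly convex entropy, minus its affine part. Indeed, the Hessian of the entropy symmetrizes $f'(0)$, so the $r_i$ can be chosen orthonormal for it. We quote the following cases in which the global solution has finite energy.
\begin{enumerate}
\item[(i)] System \eqref{NS}, for all data with $(\mathsf v_0-1,\mathsf u_0,\mathsf T_0-1)\in H^1(\rr)$, $\inf\mathsf v_0>0$ and $\inf\mathsf T_0>0$. By \cite{Jiang,LiLiang}, $\mathsf v$ and $\mathsf T$ stay between two positive constants, $(\mathsf v-1,\mathsf u,\mathsf T-1)$ is bounded in $H^1(\rr)$, and its $x$-derivative is in $L^2(Q)$. Here
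\[
\mathcal H=\tfrac12\mathsf u^2+\mathsf R(\mathsf v-1-\log\mathsf v)+c_v(\mathsf T-1-\log\mathsf T).
\]
\item[(ii)] Barotropic flow, that is, the first two equations in \eqref{NS} with $\mathsf p=\mathsf v^{-\Gamma}$, $\Gamma\ge1$, for all data with $(\mathsf v_0-1,\mathsf u_0)\in H^1(\rr)$ and $\inf\mathsf v_0>0$, by the estimates of \cite{Kanel}. Here $b_1,b_2>0$.
\item[(iii)] The general systems of \cite{Kaw83,Kaw87}, for data which are small in a Sobolev space of sufficiently high order, integrable or not.
\end{enumerate}

We denote $\cS_tU_0:=\sum_i\theta_i(t)r_i$, where $\theta_i$ solves \eqref{decoupled} with datum $l_iU_0$.

\begin{theorem}\label{thm.main}
Let $U$ be a finite-energy solution of \eqref{eq.main}. Then $\|U(t)\|\to0$ as $t\to\infty$. Moreover, let $\sigma>0$ be any function such that $t^\kappa\sigma(t)$ is nondecreasing for some $\kappa\in[0,1)$ and
\begin{equation}\label{hyp.sigma}
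\|\cS_t(3U_0)\|^2\le\sigma(t)\qquad\text{for all }t>0 .
\end{equation}
Then
\begin{equation}\label{main.conv}
\lim_{t\to\infty}\frac{\|U(t)-\cS_tU_0\|^2}{\sigma(t)}=0 .
\end{equation}
\end{theorem}

The statement has the form of Wiegner's theorem for incompressible flow \cite{Wiegner}, with the heat semigroup replaced by the nonlinear semigroup $\cS_t$. The factor $3$ leaves room to vary the coefficients $b_i$ in the proof. It plays no role in the applications, whose hypotheses are invariant under multiplication of $U_0$ by a constant.

The key to Theorem~\ref{thm.main} is a substitute for the comparison principle. Define $W_i$ by
\[
\partial_xW_i=u_i,\qquad\partial_tW_i=l_i\big(B(U)U_x-f(U)\big),\qquad W_i(0,x)=\int_0^xl_iU_0 ,
\]
and let $h_i^c$ solve $h_t+\lambda_ih_x+\frac c2h_x^2=\mu_ih_{xx}$ with the same initial value.

\begin{theorem}\label{thm.prim}
Let $U$ be a finite-energy solution of \eqref{eq.main}, and let $0<\eta<b_i$. There is a constant $C_\eta$ such that
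\[
h_i^{b_i+\eta}-C_\eta\le W_i\le h_i^{b_i-\eta}+C_\eta\qquad\text{in }Q .
\]
\end{theorem}

These two theorems reduce the identification of the profile to a scalar problem. We begin with integrable data.

\begin{cor}\label{cor.L1}
Let $U$ be a finite-energy solution with $U_0\in L^1(\rr)$, and let $\bar\theta_i$ be the self-similar solution of \eqref{decoupled} with initial datum $\big(\int_\rr l_iU_0\big)\delta_0$. Then
\[
\lim_{t\to\infty}t^{1/4}\Big\|U(t)-\sum_i\bar\theta_i(t)r_i\Big\|=0 .
\]
\end{cor}

Next we consider data such that
\begin{equation}\label{tails}
\lim_{x\to\pm\infty}|x|^\gamma U_0(x)=A_\pm\in\rr^n,\qquad\tfrac12<\gamma<1 .
\end{equation}
Let $\alpha:=\frac\gamma{1+\gamma}$, $\beta:=\frac1{1+\gamma}$ and $u_i^\infty(x):=l_iA_{\sgn x}|x|^{-\gamma}$. If $b_i>0$, let $V_i$ be the value at time $1$ of the Hopf--Lax solution of the inviscid equation $\theta_t+b_i\theta\theta_x=0$ with datum $u_i^\infty$. That is, $V_i(y)=(y-z)/b_i$, where $z$ minimizes
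\begin{equation}\label{hopflax}
z\mapsto\frac{(y-z)^2}{2b_i}+\int_0^zu_i^\infty .
\end{equation}
The minimizer is unique except for countably many $y$. If $b_i=0$, let $\theta_i^\infty$ be the solution of the linear equation \eqref{decoupled} with datum $u_i^\infty$.

\begin{cor}\label{cor.tails}
Let $U$ be a finite-energy solution whose datum satisfies \eqref{tails}.
\begin{enumerate}
\item[(a)] If $l_iU_0\in L^1(\rr)$ for every $i$ with $b_i=0$, in particular if there is no such $i$, then
\[
\lim_{t\to\infty}t^{\frac{2\gamma-1}{2(1+\gamma)}}\Big\|U(t)-\sum_{b_i>0}t^{-\alpha}V_i\Big(\frac{\cdot-\lambda_it}{t^\beta}\Big)r_i\Big\|=0 .
\]
\item[(b)] In all cases, $\displaystyle\lim_{t\to\infty}t^{\frac{2\gamma-1}4}\Big\|U(t)-\sum_{b_i=0}\theta_i^\infty(t)r_i\Big\|=0$.
\item[(c)] In all cases, if $b_i>0$, then $t^\alpha u_i(t,\lambda_it+t^\beta\,\cdot)\to V_i$ in $\mathcal D'(\rr)$ as $t\to\infty$.
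\end{enumerate}
\end{cor}

\begin{remark}
All these results hold in cases (i) and (ii) for data of any size. Part (a) always applies to barotropic flow. It applies to \eqref{NS} when the initial entropy $\mathsf s_0=\mathsf R\log\mathsf v_0+c_v\log\mathsf T_0$ is integrable, because $l_2U$ is a multiple of $\mathsf s+\mathcal H$. If in addition $(A_+,A_-)\ne(0,0)$, the energy is asymptotic to a positive multiple of $t^{-(2\gamma-1)/(1+\gamma)}$, whereas linear theory gives the slower rate $t^{-(2\gamma-1)/2}$.
\end{remark}

\subsection{Strategy}

\noindent\emph{Transversality.} The densities $u_j^2$ satisfy balance laws whose sources turn out to be integrable in $Q$. This follows from the bound $u_ju_k\in L^2(Q)$, $j\ne k$, which we prove with an interaction functional. Such functionals go back to Glimm \cite{Glimm} and Bony \cite{Bony}. They were used for viscous systems in $BV$ by Bianchini and Bressan \cite{BB}, and for $L^2$ densities of dispersive equations in \cite{PV,IT}. As a consequence, the energy controls the integral of $u_j^2$ against any density that travels with a speed close to $\lambda_i$. For a Gaussian density, estimates of this type are used in \cite{HLM}.

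\noindent\emph{The primitives.} We test the equation for the primitive of $u_i$ with the solution of an adjoint problem, in the spirit of \cite{Evans}. Replacing $b_i$ by $b_i\pm\eta$ produces a term with a sign. This term absorbs all the errors which are not transversal, and no smallness of the energy is needed.

\noindent\emph{From primitives to the energy norm.} A relative entropy for the Hopf--Cole transforms converts the bounds on the primitives into a bound for $\int_0^t\|U-\cS_sU_0\|^2ds$. To obtain convergence at every time we use the monotonicity of the entropy and a smoothing estimate for the Burgers equation that does not depend on the size of the nonlinearity.

\subsection{Organization of the paper}
Section~\ref{sect-burgers} contains the scalar estimates, and Section~\ref{sect-transv} the interaction estimates. In Section~\ref{sect-prim} we prove Theorem~\ref{thm.prim} and the decay of the energy. The proof of Theorem~\ref{thm.main} is completed in Section~\ref{sect-energy}, and the corollaries are proved in Section~\ref{sect-profiles}.

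\section{Estimates for the Burgers equation}\label{sect-burgers}

In this section $\mu>0$ is fixed, $G_t$ is the kernel of $\partial_t-\mu\partial_{xx}$, and $c\ge0$. We consider
\begin{equation}\label{burgers}
\theta_t+c\theta\theta_x=\mu\theta_{xx},\qquad\theta(0)=\theta_0\in H^1(\rr).
\end{equation}
We call \emph{primitive} of $\theta$ a solution $h$ of $h_t+\frac c2h_x^2=\mu h_{xx}$ with $h_x=\theta$. It is given by the Hopf--Cole formula \cite{Hopf}
\begin{equation}\label{HC}
h(t)=-\frac{2\mu}c\log\big(G_t\ast e^{-ch_0/2\mu}\big),
\end{equation}
or by $h(t)=G_t\ast h_0$ if $c=0$. We use the following classical facts. The solution belongs to $C([0,\infty);H^1)$, and to every $H^k$ for $t>0$. The quantities $\|\theta\|_\infty$ and $\int(|\theta|-k)_+\,dx$, $k>0$, are nonincreasing. Finally,
\begin{equation}\label{oleinik}
\frac d{dt}\|\theta\|^2=-2\mu\|\theta_x\|^2,\qquad c\,\theta_x\le\frac1t .
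\end{equation}

\subsection{Smoothing}
The first lemma says that the energy is not dissipated abruptly, even when shock layers are present.

\begin{lemma}\label{lem.smooth}
There is $C=C(\mu)$ such that:
\begin{enumerate}
\item[(a)] $t\|\theta_x(t)\|^2\le C\|\theta_0\|^2$ for $t>0$;
\item[(b)] if $\frac t2\le s\le t$, then $\|\theta(s)\|^2-\|\theta(t)\|^2$ and $\|\theta(t)-\theta(s)\|^2$ are at most $C\frac{t-s}t\|\theta(\frac t4)\|^2$;
\item[(c)] $\|\theta(t)\|\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The case $c=0$ is standard. If $c>0$, by scaling we may assume that $c=\mu=1$ and prove the estimate at $t=1$. Let $p:=\theta_x$ and $\Psi(p):=\sqrt{1+p^2}-1$. Since $p_t+(\theta p)_x=p_{xx}$ and $p\Psi'-\Psi=\Psi/\sqrt{1+p^2}$,
\[
\frac d{dt}\int\Psi(p)\le\int p\,(\Psi-p\Psi')\le\int\Psi(p).
\]
By \eqref{oleinik}, $\|p(s)\|^2\le\|\theta_0\|^2$ for some $s\in(0,1)$. Hence
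\begin{equation}\label{huber}
\int\min\{p^2,|p|\}\le C\|\theta_0\|^2\qquad\text{at }t=1 .
\end{equation}

The flux $q:=\frac12\theta^2-p=-h_t$ solves $q_t+\theta q_x=q_{xx}$. By \eqref{HC}, $\frac12\log t-\frac12h(t,x)$ is a convex function of $1/t$ for each $x$, which means that $q_t\ge-2q/t-1/t^2$. From now on $t=1$, so that $q\ge-1$ and $q_t\ge-2q-1$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,1]$ and $\chi'=1$ on $[2,\infty)$. Multiplying the equation for $q$ by $\chi'(q)$ we get
\[
-\int p\,\chi(q)\le-\int\chi'(q)q_t\le3\int_{\{q>1\}}q .
\]
Where $q>1$, either $q\le\theta^2$, or $q\le2|p|$ and $|p|>\frac12$. Thus the last integral is at most $C\|\theta_0\|^2$, by \eqref{huber}. Moreover,
\[
|q-\chi(q)|^2\le C\min\{q^2,1\}\le C\big(\theta^2+\min\{p^2,1\}\big).
\]
Therefore
\[
\|p\|^2=-\int pq=-\int p\,\chi(q)-\int p\,(q-\chi(q))\le C\|\theta_0\|^2+C\|p\|\|\theta_0\|,
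\]
which proves (a).

(b) The first bound follows from \eqref{oleinik} and (a), applied from time $\frac t4$. In the same way,
\[
\langle\theta(t)-\theta(s),\theta(t)\rangle=\int_s^t\!\!\int\Big(\frac c2\theta^2-\mu\theta_x\Big)(\tau,x)\,\theta_x(t,x)\,dx\,d\tau\le C\,\frac{t-s}t\,\|\theta(\tfrac t4)\|^2 .
\]
We conclude with $\|\theta(t)-\theta(s)\|^2=\|\theta(s)\|^2-\|\theta(t)\|^2+2\langle\theta(t)-\theta(s),\theta(t)\rangle$.

(c) By (a), $\|\theta(t)\|_\infty\to0$. Apply dominated convergence to $\|\theta(t)\|^2=2\int_0^\infty\!\int(|\theta(t)|-k)_+\,dx\,dk$.
\end{proof}

\subsection{Dependence on the coefficient and on the datum}
For $c>0$ let
\[
g(Y):=Y+\frac{2\mu}c\big(e^{-cY/2\mu}-1\big).
\]
This function is nonnegative and convex, $g(0)=g'(0)=0$, $g'<1$, and $\frac c2g'+\mu g''=\frac c2$.

\begin{lemma}\label{lem.rel}
Let $c>0$, and let $h$ be the primitive of a solution $\theta$ of \eqref{burgers} that starts at time $T$. Let
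\[
w_t+\frac c2w_x^2-\mu w_{xx}=R+P_x,\qquad Y:=w-h,
\]
where $Y$, $P$ and $(Y_t,R)$ are locally bounded in time with values in $H^2$, $H^1$ and $L^2$, respectively. Then, for $t>T$,
\[
\frac d{dt}\int g(Y)+\frac c2\|Y_x\|^2\le\frac1{t-T}\int g(Y)+\int g'(Y)R-\int g''(Y)Y_xP .
\]
\end{lemma}

\begin{proof}
Multiply $Y_t+c\theta Y_x+\frac c2Y_x^2-\mu Y_{xx}=R+P_x$ by $g'(Y)$ and integrate by parts. The second term gives $-\int c\theta_xg(Y)$, to which we apply \eqref{oleinik}.
\end{proof}

Let $\sigma$ be a positive function such that $t^\kappa\sigma(t)$ is nondecreasing, $0\le\kappa<1$, and let $J(t):=t\sigma(t)$. Then $J$ is increasing, $J(t)\ge J(1)t^{1-\kappa}$ for $t\ge1$, and
\begin{equation}\label{J}
\int_0^t\frac{J(s)}s\,ds=\int_0^t\sigma\le\frac{J(t)}{1-\kappa}.
\end{equation}
We write $\theta^c$ and $h^c$ to show the dependence on $c$, with $h_0$ fixed.

\begin{lemma}\label{lem.dep}
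Let $b>0$ and assume that $\|\theta^{3b}(t)\|^2\le\sigma(t)$ for $t>0$. There is $C$ such that, for $c,c'\in[\frac b2,\frac{3b}2]$:
\begin{enumerate}
\item[(a)] $\int_0^t\|\theta^c\|^2\le CJ(t)$;
\item[(b)] $\int_0^t\|\theta^c-\theta^{c'}\|^2\le C|c-c'|J(t)$;
\item[(c)] if $\xi$ solves \eqref{burgers} from time $T>0$, with coefficient $c$, and its primitive $\tilde h$ satisfies $\tilde h(T)-h^c(T)\in H^1$, then $\int_T^t\|\xi-\theta^c\|^2=o(J(t))$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N^c:=h^0-h^c$. By \eqref{HC}, $c\mapsto cN^c$ is convex and vanishes at $c=0$ together with its derivative. Hence $N^c$ is nonnegative and nondecreasing in $c$. Since $N^c_t-\mu N^c_{xx}=\frac c2(\theta^c)^2$,
\[
\|N^c(t)\|_1=\frac c2\int_0^t\|\theta^c\|^2 .
\]
In particular $\|N^{3b}(t)\|_1\le CJ(t)$, and (a) follows.

(b) Let $c'<c$ and $Y:=h^{c'}-h^c\ge0$. By convexity, $cY\le cN^c-c'N^{c'}\le2(c-c')N^{3b}$. Thus $\int g(Y)\le\|Y\|_1\le C(c-c')J$. We apply Lemma~\ref{lem.rel} with $w=h^{c'}$, $R=\frac{c-c'}2(\theta^{c'})^2$ and $P=0$, integrate in time, and use (a) and \eqref{J}.

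(c) Let $Y:=\tilde h-h^c$, $L:=\|Y(T)\|_\infty$, $k:=\frac c{2\mu}$ and $\Phi:=e^{-kh^c(T)}$. By \eqref{HC},
\[
e^{-kY(t)}=\frac{G_{t-T}\ast(\Phi e^{-kY(T)})}{G_{t-T}\ast\Phi}.
\]
Hence $|Y|\le L$ and, by the Cauchy--Schwarz inequality,
\[
Y(t)^2\le C_L\,\frac{G_{t-T}\ast\Phi^2}{(G_{t-T}\ast\Phi)^2}\;G_{t-T}\ast Y(T)^2 .
\]
Jensen's inequality gives $\Phi^2\le G_T\ast e^{-2kh_0}$, so that the quotient is at most $e^{2k(h^c-h^{2c})}\le e^{2kN^{3b}}$. Splitting the line according to whether $N^{3b}(t)\le m$ or not, we obtain
\[
\|Y(t)\|^2\le C_Le^{2km}\|Y(T)\|^2+CL^2J(t)/m\qquad\text{for every }m>0 .
\]
Therefore $\int g(Y(t))\le C_L\|Y(t)\|^2=o(J(t))$. Lemma~\ref{lem.rel}, with $h=h^c$, $w=\tilde h$ and $R=P=0$, and \eqref{J} finish the proof.
\end{proof}

\section{Interaction estimates}\label{sect-transv}

From now on $U$ is a finite-energy solution. Since its values lie in a compact set, we may assume that $f$ and $B$ are defined in $\rr^n$. Constants $C$ may depend on the system and on $U$. We denote by $\delta_T$ any nonnegative quantity that tends to $0$ as $T\to\infty$, and by $\iint$ the integral over $(T,t)\times\rr$. We set
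\[
E(t):=\|U(t)\|^2,\qquad E_T:=\sup_{t\ge T}E(t),\qquad I(t):=\int_0^tE .
\]
The solution is bounded in $H^1$ and $U_t$ is bounded in $H^{-1}$. Hence $U$ is uniformly continuous in time with values in $L^2\cap L^\infty$. Since $\int_0^\infty\|U\|_\infty^4\le C\int_0^\infty\|U_x\|^2<\infty$, it follows that $\|U(t)\|_\infty\to0$. The monotonicity of the entropy then gives, for large $T$,
\begin{equation}\label{mono}
E(t)\le(1+\delta_T)E(s)\qquad\text{if }T\le s\le t .
\end{equation}

\subsection{The energy of each field}
We shall use the following inequality. Let $m_1,m_2$ be bounded functions in $L^\infty(T,t;L^1)$ that satisfy $\partial_tm_k+\partial_xq_k=s_k$, with $q_k\in L^2$ and $s_k\in L^1$ in $(T,t)\times\rr$. Then
\begin{equation}\label{interaction}
\Big|\iint(q_1m_2-m_1q_2)\Big|\le\Big(2\sup\|m_1\|_1+\iint|s_1|\Big)\sup\|m_2\|_1+\sup\|m_1\|_1\iint|s_2| .
\end{equation}
To prove it, mollify in $x$ and compute the time derivative of $\int_\rr m_1(x)\int_{-\infty}^xm_2(y)\,dy\,dx$.

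\begin{lemma}\label{lem.balance}
For every $j$ there are $F_j$ and $\Sigma_j\in L^1(Q)$ such that
\[
\partial_tu_j^2+\partial_x(\lambda_ju_j^2+F_j)=\Sigma_j,\qquad|F_j|\le C\big(|U|u_j^2+|u_j||U_x|\big).
\]
\end{lemma}

\begin{proof}
Write $l_jf(U)=\lambda_ju_j+n_j(U)$, where $n_j$ vanishes to second order at $0$. Multiplying the equation for $u_j$ by $2u_j$,
\[
\partial_tu_j^2+\lambda_j\partial_xu_j^2+2u_j\partial_xn_j(U)=\partial_x\big(2u_jl_jBU_x\big)-2\partial_xu_j\,l_jBU_x .
\]
Let $a_k(s):=(\partial n_j/\partial u_k)(sr_j)$, so that $a_k(0)=0$, and let $\omega_j:=\sum_{k\ne j}|u_ju_k|$. Then
\begin{align*}
u_j\partial_xn_j(U)&=\sum_ku_ja_k(u_j)\partial_xu_k+O(\omega_j|U_x|)\\
&=\partial_x\Big(\int_0^{u_j}sa_j(s)\,ds+\sum_{k\ne j}u_ja_k(u_j)u_k\Big)+O(\omega_j|U_x|).
\end{align*}
This gives the balance law and the bound on $F_j$, with $|\Sigma_j|\le C(|U_x|^2+\omega_j|U_x|)$.

It remains to show that $\mathcal B:=\sum_{j\ne k}\iint u_j^2u_k^2$ is bounded as $t\to\infty$. It is finite for each $t$, and $\iint|\Sigma_j|\le C(1+\mathcal B^{1/2})$. We apply \eqref{interaction} with $m_1=u_j^2$ and $m_2=u_k^2$. The integrand is $(\lambda_j-\lambda_k)u_j^2u_k^2+F_ju_k^2-F_ku_j^2$, and
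\[
|F_j|u_k^2\le C\|U\|_\infty\big(u_j^2u_k^2+|U_x|^2\big).
\]
Hence $\mathcal B\le C+C\mathcal B^{1/2}+\delta_T\mathcal B$, and it suffices to fix $T$ large.
\end{proof}

Whenever we study one field $i$, we use the frame that moves with speed $\lambda_i$. This replaces $f(U)$ by $f(U)-\lambda_iU$. Thus
\[
\lambda_i=0,\qquad\lambda_j\ne0\ \text{ for }j\ne i,
\]
and we write $b=b_i$, $\mu=\mu_i$, $W=W_i$, $\hat u:=(u_j)_{j\ne i}$.

\begin{lemma}\label{lem.transv}
There are $T_0$, $a_0>0$ and $C$ with the following property. Let $T_0\le T<t$, and let $\rho\ge0$ be a bounded function in $L^\infty(T,t;L^1)\cap L^2(T,t;H^1)$ such that
\[
\rho_t+(a\rho+\nu\rho_x+\Gamma)_x=\Pi,
\]
where $|a|\le a_0$, $\nu\in[-\mu,\mu]$ is a constant, $\Gamma\in L^2$ and $\Pi\in L^1$. Then
\[
\iint|\hat u|^2\rho\le C(E_T+\delta_T)\Big(\sup\|\rho\|_1+\iint|\Pi|\Big)+C\iint\big(|U_x|^2\rho+|\hat u|^2|\Gamma|\big).
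\]
\end{lemma}

\begin{proof}
Let $j\ne i$. We apply \eqref{interaction} with $m_1=u_j^2$ and $m_2=\rho$. By Lemma~\ref{lem.balance}, $\iint|\Sigma_j|\le\delta_T$. After one integration by parts, the integrand is
\[
\big(\lambda_ju_j^2+F_j-au_j^2+2\nu u_j\partial_xu_j\big)\rho-u_j^2\Gamma .
\]
If $T_0$ is large and $a_0$ is small, the parenthesis differs from $\lambda_ju_j^2$ by at most $\frac12|\lambda_j|u_j^2+C|U_x|^2$.
\end{proof}

\subsection{The equation for the primitive}
The off-diagonal entries $B_{ij}:=l_iB(0)r_j$ produce linear terms in the equation for $W$. We remove them by a normal form, as in the small-data theory \cite{Liu,Kaw87}, and mollify the correction to avoid a loss of derivatives. Let $K(x):=\frac12e^{-|x|}$ and
\[
w:=W+\sum_{j\ne i}\frac{B_{ij}}{\lambda_j}K\ast u_j,\qquad v:=w_x,\qquad e:=v-u_i .
\]
For $p=2,\infty$ we have
\begin{equation}\label{corr}
\|w-W\|_p+\|e\|_p\le C\|U\|_p,\qquad\|e\|+\|v_x\|\le C\|U_x\| .
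\end{equation}
Also, $w_t$ is bounded in $L^2$. Hence $w(t)-h^c(t)\in H^2$, locally uniformly in $t\ge0$, where $h^c$ is the primitive of the solution of \eqref{burgers} with $h^c(0)=W(0)$.

\begin{lemma}\label{lem.normal}
We have
\begin{equation}\label{eq.w}
w_t+\frac b2v^2-\mu w_{xx}=R+P_x,
\end{equation}
where $P$ is bounded in $H^1$, $\|P\|\le C\|U_x\|$, and
\begin{equation}\label{R0}
|R|\le C\big(|U||\hat u|+|U|^3+|U||U_x|+b|e|(|U|+|e|)\big).
\end{equation}
In particular $\|R\|_1\le C(E+\|U_x\|^2)$, and for every $\eta>0$ there is $C_\eta$ such that, for large times,
\begin{equation}\label{R1}
|R|\le\eta v^2+C_\eta\big(|\hat u|^2+|U_x|^2+e^2\big).
\end{equation}
\end{lemma}

\begin{proof}
With $n_j$ as in the proof of Lemma~\ref{lem.balance},
\begin{align*}
W_t&=-n_i(U)+\mu\partial_xu_i+\sum_{j\ne i}B_{ij}\partial_xu_j+O(|U||U_x|),\\
\partial_t(K\ast u_j)&=-\lambda_j\partial_xK\ast u_j-\partial_xn_j(U)+\partial_x\big(n_j(U)-K\ast n_j(U)+K\ast(l_jBU_x)\big).
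\end{align*}
Thus \eqref{eq.w} holds with $R=\frac b2v^2-n_i(U)+O(|U||U_x|)$ and
\[
P=-\mu e+\sum_{j\ne i}B_{ij}\Big(u_j-K\ast u_j+\frac{n_j(U)-K\ast n_j(U)+K\ast(l_jBU_x)}{\lambda_j}\Big).
\]
The bounds follow from $\|\phi-K\ast\phi\|\le\|\phi_x\|$ and $n_i(U)=\frac b2u_i^2+O(|U||\hat u|+|U|^3)$. For \eqref{R1} we use $|U|\le|v|+|e|+|\hat u|$ and $\|U(t)\|_\infty\to0$.
\end{proof}

\section{The primitives: proof of Theorem~\ref{thm.prim}}\label{sect-prim}

We now compare $w$ with solutions of scalar equations: pointwise if $b>0$, and in $L^2$ if $b=0$. The errors are proportional to $E_T$, which we do not yet know to be small. We then use these estimates to show that $E_T\to0$.

\subsection{The case $b>0$}

\begin{proposition}\label{prop.sandwich}
Let $0<\eta\le\min\{1,\frac b2\}$. Let $\underline h$ and $\overline h$ be the primitives of the solutions of \eqref{burgers} that start at time $T$, have coefficients $b+\eta$ and $b-\eta$, and satisfy $\underline h(T)=\overline h(T)=w(T)$. If $T$ is large, depending on $\eta$, then
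\[
\underline h-C_\eta(E_T+\delta_T)\le w\le\overline h+C_\eta(E_T+\delta_T)\qquad\text{in }[T,\infty)\times\rr ,
\]
where $C_\eta$ does not depend on $T$.
\end{proposition}

\begin{proof}
Let $h$ be the function with coefficient $b\pm\eta$, $\theta:=h_x$ and $Y:=w-h$. By \eqref{eq.w},
\[
Y_t+aY_x-\mu Y_{xx}=\pm\frac\eta4(v^2+\theta^2)+R+P_x,\qquad a:=\frac12\Big(b\pm\frac\eta2\Big)(v+\theta).
\]
By \eqref{corr} and the maximum principle for $\theta$, $|v|+|\theta|+|a|\le\delta_T$.

Fix $t>T$ and $x_0\in\rr$. Let $\varphi\in C^\infty_c((x_0-1,x_0+1))$, with $0\le\varphi\le1$ and $\int\varphi=1$. Let $\rho$ solve the backward problem
\[
\rho_s+(a\rho)_x+\mu\rho_{xx}=0\quad\text{for }T<s<t,\qquad\rho(t)=\varphi .
\]
Then $\rho\ge0$ and $\int\rho=1$. Duhamel's formula on intervals of length at most one gives $\sup\rho\le\max\{1,\|G_1\|_\infty\}+C\sup|a|\sup\rho$. Hence $\rho\le C$ if $T$ is large. Let
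\[
\mathcal A:=\iint(v^2+\theta^2)\rho .
\]
The energy estimate for $\rho$ gives $\iint\rho_x^2\le C(1+\iint a^2\rho^2)\le C(1+\mathcal A)$. Therefore
\[
\Big|\iint P\rho_x\Big|\le\delta_T(1+\mathcal A).
\]
By \eqref{R1}, the bound $\rho\le C$, and Lemma~\ref{lem.transv} with $\nu=\mu$ and $\Gamma=\Pi=0$,
\[
\iint|R|\rho\le\frac\eta8\mathcal A+C_\eta(E_T+\delta_T).
\]
Testing the equation for $Y$ with $\rho$ and using $Y(T)=0$, we get
\[
\pm\int Y(t)\varphi\ge\Big(\frac\eta8-\delta_T\Big)\mathcal A-C_\eta(E_T+\delta_T).
\]
The first term on the right is nonnegative for large $T$. Since $|Y_x|\le\delta_T$, the integral on the left differs from $Y(t,x_0)$ by at most $\delta_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.prim}]
Since $h^c$ is nonincreasing in $c$, we may assume that $\eta$ is small. Fix $T$ as in Proposition~\ref{prop.sandwich}. The functions $w-h^{b\pm\eta}$ are bounded in $[0,T]\times\rr$. By \eqref{HC}, $\underline h-h^{b+\eta}$ and $\overline h-h^{b-\eta}$ are then bounded in $[T,\infty)\times\rr$. Finally, $w-W$ is bounded.
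\end{proof}

\subsection{The case $b=0$}

\begin{proposition}\label{prop.linear}
Let $b=0$ and $Z:=w-h^0$. For $T_0\le T<t$,
\[
\mathcal Z:=\sup_{[T,t]}\|Z\|^2+\int_T^t\|Z_x\|^2\le C(E_T+\delta_T)I(t)+C_T ,
\]
where $C$ does not depend on $T$ or $t$, and $C_T$ does not depend on $t$.
\end{proposition}

\begin{proof}
We have $Z_t-\mu Z_{xx}=R+P_x$. Let
\[
\mathcal R:=\iint|ZR|,\qquad\mathcal T:=\iint|\hat u|^2Z^2,\qquad\mathcal X:=1+\mathcal Z+\mathcal R .
\]
The energy estimate gives $\mathcal X\le C_T+C\mathcal R$. Moreover, $\int_T^t\|Z\|_\infty^4\le\mathcal Z^2$.

Since $E$ and $\|U_x\|$ are bounded, the $L^1(\rr)$ norm of $|U|^3+|U||U_x|$ is at most $CE^{1/2}\|U_x\|^{1/2}$. Hence \eqref{R0} and H\"older's inequality give
\[
\mathcal R\le C(\mathcal TI)^{1/2}+C\mathcal Z^{1/2}\Big(\int_T^tE^{2/3}\|U_x\|^{2/3}\Big)^{3/4}\le C(\mathcal TI)^{1/2}+\delta_T(\mathcal ZI)^{1/2}.
\]

To estimate $\mathcal T$, observe that $\rho:=Z^2$ satisfies
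\[
\rho_t-(\mu\rho_x+2ZP)_x=\Pi:=2ZR-2Z_xP-2\mu Z_x^2 ,
\]
and that $\sup\|\rho\|_1+\iint|\Pi|\le C\mathcal X$. Furthermore,
\[
\iint|U_x|^2Z^2\le\mathcal Z\Big(\int_T^t\|U_x\|^4\Big)^{1/2}\le\delta_T\mathcal Z,\qquad\iint|\hat u|^2|ZP|\le\delta_T\mathcal T^{1/2}.
\]
Lemma~\ref{lem.transv} yields $\mathcal T\le C(E_T+\delta_T)\mathcal X$. Thus $\mathcal X\le C_T+C\big((E_T+\delta_T)\mathcal XI\big)^{1/2}$, and the result follows.
\end{proof}

\subsection{Decay of the energy}

\begin{proposition}\label{prop.decay}
We have $E(t)\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
By \eqref{mono}, it is enough to show that $\int_{t/2}^t\|u_i\|^2=o(t)$ for every $i$. Since $e\in L^2(Q)$, we may interchange $u_i$ and $v$ in time integrals.

Let $b=0$. By Proposition~\ref{prop.linear}, $\|Z(t)\|^2\le Ct$ for large $t$. Since $Z_{xx}\in L^2(Q)$,
\[
\int_{t/2}^t\|Z_x\|^2\le\int_{t/2}^t\|Z\|\|Z_{xx}\|\le Ct\Big(\int_{t/2}^t\|Z_{xx}\|^2\Big)^{1/2}=o(t).
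\]
As $v=Z_x+\theta^0$, we conclude by Lemma~\ref{lem.smooth}(c).

Let now $b>0$. Fix $\eps>0$ and a large $T$. For $t>T$ let $\psi(x):=\psi_0(x/(\eps t))$, where $\psi_0\in C_c^\infty(\rr)$, $0\le\psi_0\le1$, and $\psi_0=1$ near $0$. Testing the balance law for $u_i^2$ with $1-\psi$, we get, for $T\le s\le t$,
\[
\int u_i^2(s)(1-\psi)\le\int u_i^2(T)(1-\psi)+\delta_T+\frac C{\eps t}\int_T^t\big(\|U\|_\infty+\|U_x\|\big).
\]
The first and the last terms on the right tend to $0$ as $t\to\infty$.

Next we test \eqref{eq.w} with $\psi$:
\[
\frac b2\iint v^2\psi=\int\big(w(T)-w(t)\big)\psi+\iint R\psi-\iint(\mu v+P)\psi' .
\]
The last term is $o(t)$, because $\|\psi'\|\to0$. By \eqref{R1} and Lemma~\ref{lem.transv} with $\rho=\psi$,
\[
\iint|R|\psi\le\frac b4\iint v^2\psi+C\eps t+C .
\]
Proposition~\ref{prop.sandwich}, with $\eta=\min\{1,\frac b2\}$, gives $w(T)-w(t)\le\underline h(T)-\underline h(t)+C$, with $C$ independent of $T$. By Lemma~\ref{lem.smooth}(c),
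\[
\int\big(\underline h(T)-\underline h(t)\big)\psi=\iint\Big(\frac{b+\eta}2\underline h_x^2\psi+\mu\underline h_x\psi'\Big)=o(t).
\]
Altogether, $\limsup_{t\to\infty}\frac1t\int_T^t\|u_i\|^2\le C\eps+\delta_T$. The left-hand side does not depend on $\eps$ or $T$, so it vanishes.
\end{proof}

\section{The energy norm: proof of Theorem~\ref{thm.main}}\label{sect-energy}

It remains to prove \eqref{main.conv}. Let $\sigma$ be as in the theorem, $J(t)=t\sigma(t)$, and
\[
\Theta(t):=\cS_tU_0,\qquad M(t):=\sup_{1\le s\le t}\frac{I(s)}{J(s)} .
\]
In the moving frame, the $i$-th component of $\Theta$ is $\theta^b$, and that of $\cS_t(3U_0)$ is $3\theta^{3b}$. Hence Lemma~\ref{lem.dep} applies when $b>0$, and $\int_0^t\|\Theta\|^2\le CJ(t)$. From now on constants may depend on $\sigma$.

\subsection{Convergence in the mean}

\begin{proposition}\label{prop.mean}
Fix $i$. For every small $\eta>0$ there are $T\ge1$ and a solution $\xi$ of \eqref{burgers} for $t>T$, with primitive $h$, such that the following holds for $t\ge T$. Let
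\[
\Omega(t):=C\sqrt\eta\,(1+M(t))J(t)+C_\eta ,
\]
where $C$ is a suitable constant independent of $\eta$. Then:
\begin{enumerate}
\item[(a)] $\int_T^t\big(\|u_i-\xi\|^2+\|\xi-\theta^b\|^2\big)\le\Omega(t)$;
\item[(b)] $w-h=Y_1+Y_2$, with $Y_1\ge0$ and $\|Y_1(t)\|_1+\|Y_2(t)\|^2\le\Omega(t)$.
\end{enumerate}
If $b>0$, the coefficient of $\xi$ is $b+\eta$. If $b=0$, then $\xi=\theta^0$ and $Y_1=0$.
\end{proposition}

\begin{proof}
If $b=0$, this follows from Propositions~\ref{prop.linear} and~\ref{prop.decay}. Let $b>0$. By Proposition~\ref{prop.decay}, $E_T=\delta_T$. We shall take $T$ large in terms of $\eta$; once it is fixed, constants that depend on $T$ are denoted by $C_\eta$.

Let $\underline h,\overline h$ be as in Proposition~\ref{prop.sandwich}, and set
\[
h:=\underline h,\qquad\xi:=h_x,\qquad\bar\xi:=\overline h_x,\qquad D:=\overline h-\underline h\ge0,\qquad Y:=w-h .
\]
For large $T$ we have
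\begin{equation}\label{Ybounds}
-\eta\le Y\le D+\eta .
\end{equation}

\emph{The scalar solutions.} By Lemma~\ref{lem.dep},
\begin{equation}\label{xi}
\int_T^t\big(\|\xi\|^2+\|\bar\xi\|^2\big)\le CJ(t)+C_T,\qquad
\int_T^t\big(\|\xi-\theta^b\|^2+\|\bar\xi-\theta^b\|^2\big)\le C\eta J(t)+C_\eta ,
\end{equation}
with $C$ independent of $T$ and $\eta$. The function $D$ vanishes at time $T$ and solves
\[
D_t-\mu D_{xx}=\Pi:=\frac{b+\eta}2\xi^2-\frac{b-\eta}2\bar\xi^2 .
\]
Hence $\|D(t)\|_1=\iint\Pi$, and \eqref{xi} and the Cauchy--Schwarz inequality give
\begin{equation}\label{D}
\|D(t)\|_1\le C\sqrt\eta\,J(t)+C_\eta .
\end{equation}
Moreover $\|D\|_\infty\le\|D\|_1+\|D_x\|_\infty$. Lemma~\ref{lem.transv}, with $\rho=D$, and the first bound in \eqref{xi} give
\begin{equation}\label{Dtransv}
\iint|\hat u|^2D\le\delta_TJ(t)+C_T .
\end{equation}

\emph{Proof of \textup{(b)}.} Let $Y_1:=(Y-\eta)_+$ and $Y_2:=\min\{Y,\eta\}$. By \eqref{Ybounds}, $Y_1\le D$ and $|Y_2|\le\eta$. We have $Y(T)=0$ and
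\[
Y_t-\mu Y_{xx}=\Big(\frac{b+\eta}2\xi^2-\frac b2v^2+R\Big)+P_x .
\]
Accordingly, Duhamel's formula gives $Y=Y'+Y''$, with
\[
\|Y'(t)\|_1\le C\big(I(t)+J(t)\big)+C_\eta,\qquad\|Y''(t)\|^2\le C\iint P^2\le C .
\]
Since $Y_2^2\le2\eta|Y'|+2|Y''|^2$, part (b) follows from these bounds and \eqref{D}.

\emph{Proof of \textup{(a)}.} We apply Lemma~\ref{lem.rel} with $c=b+\eta$ and with $R+\frac\eta2v^2$ in place of $R$. By \eqref{Ybounds},
\[
g(Y)\le Y_1+CY_2^2,\qquad|g'(Y)|\le C\big(\eta+\min\{D,1\}\big),\qquad0<g''(Y)\le C .
\]
Integrating from $2T$ to $t>2T$, we get
\[
\int_{2T}^t\|v-\xi\|^2\le C_\eta+C\int_{2T}^t\frac{\Omega(s)}s\,ds+C\eta I(t)+C\iint\min\{D,1\}|R| .
\]
By \eqref{J} and $\log t=o(J(t))$, the first integral on the right has a bound of the form $\Omega(t)$. By \eqref{R1} and \eqref{Dtransv}, the last one is at most
\[
C\eta I(t)+C_\eta'\,\delta_TJ(t)+C_\eta ,
\]
where $C_\eta'$ is the constant in \eqref{R1}, which does not depend on $T$. We take $T$ so large that $C_\eta'\delta_T\le\eta$. Since $u_i-v\in L^2(Q)$, this and \eqref{xi} prove (a).
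\end{proof}

Adding (a) over $i$, we obtain
\[
\int_0^t\|U-\Theta\|^2\le C\sqrt\eta\,(1+M(t))J(t)+C_\eta\qquad\text{for }t\ge1 .
\]
As $I(t)\le2\int_0^t\|U-\Theta\|^2+CJ(t)$, it follows that $M(t)\le C\sqrt\eta\,M(t)+C_\eta$. Choosing one small value of $\eta$ shows that $M$ is bounded. Letting then $t\to\infty$ and $\eta\to0$, we conclude that
\begin{equation}\label{mean}
\int_0^t\|U-\Theta\|^2=o(J(t)).
\end{equation}

\subsection{Convergence at every time}
We use the identity
\begin{equation}\label{polar}
\|U-\Theta\|^2=\big(\|U\|^2-\|\Theta\|^2\big)-2\langle U-\Theta,\Theta\rangle
\end{equation}
and show that each of the two terms on the right is bounded above by $o(\sigma)$.

The norms of $\Theta$ and $\xi$ are nonincreasing, and $E$ satisfies \eqref{mono}. Hence the bounds on their time integrals give, for large $t$,
\begin{equation}\label{size}
\|U(s)\|^2+\|\Theta(s)\|^2+\|\xi(s)\|^2\le C\sigma(t)\qquad\text{for }\tfrac t4\le s\le t ,
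\end{equation}
with $C$ independent of $\eta$.

Let $0<\eps<\frac14$. By \eqref{mean}, there is $s\in[(1-\eps)t,t]$ such that $\|U(s)-\Theta(s)\|^2=o(\sigma(t))$. By \eqref{mono}, \eqref{size} and Lemma~\ref{lem.smooth}(b),
\[
\|U(t)\|^2\le\|\Theta(s)\|^2+o(\sigma(t))\le\|\Theta(t)\|^2+C\eps\sigma(t)+o(\sigma(t)).
\]
Since $\eps$ is arbitrary, this takes care of the first term in \eqref{polar}.

For the second one, fix $i$ and $\eta$. For large $t$ we have $\Omega(t)\le C\sqrt\eta\,t\sigma(t)$. By Proposition~\ref{prop.mean}(a), there is $s\in[(1-\eta^{1/4})t,t]$ with $\|\xi(s)-\theta^b(s)\|^2\le C\eta^{1/4}\sigma(t)$. Lemma~\ref{lem.smooth}(b), applied to $\xi$ and to $\theta^b$, then gives
\begin{equation}\label{xitheta}
\|\xi(t)-\theta^b(t)\|^2\le C\eta^{1/4}\sigma(t).
\end{equation}
By Lemma~\ref{lem.smooth}(a) and \eqref{size}, $\|\xi_x(t)\|^2\le C\sigma(t)/t$. If $b>0$, also $\xi_x\le C/t$, by \eqref{oleinik}. Integrating by parts and using Proposition~\ref{prop.mean}(b) and \eqref{corr}, we get, for large $t$,
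\begin{align*}
\langle u_i-\xi,\xi\rangle&=-\int\big(Y_1+Y_2+W-w\big)\xi_x\\
&\ge-\frac Ct\|Y_1\|_1-\big(\|Y_2\|+C\|U\|\big)\|\xi_x\|\ge-C\eta^{1/4}\sigma(t).
\end{align*}
Together with \eqref{size} and \eqref{xitheta}, this yields $\langle u_i-\theta^b,\theta^b\rangle\ge-C\eta^{1/8}\sigma(t)$ for large $t$. We add over $i$ and let $\eta\to0$. This completes the proof of Theorem~\ref{thm.main}.\qed

\section{Asymptotic profiles}\label{sect-profiles}

Only scalar facts are needed in this section. Each field is again considered in its own frame.

\begin{proof}[Proof of Corollary~\ref{cor.L1}]
For integrable data the solution of \eqref{burgers} satisfies $\|\theta(t)\|\le Ct^{-1/4}$ and $t^{1/4}\|\theta(t)-\bar\theta(t)\|\to0$, where $\bar\theta$ is the self-similar solution with the same mass \cite{EZ}. Apply Theorem~\ref{thm.main} with $\sigma(t)=Ct^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.tails}]
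By \eqref{tails}, $|U_0(x)|\le C(1+|x|)^{-\gamma}$. We first describe the scalar solutions.

Let $b>0$. By \cite[Theorem~1.2]{DIQ} with $q=2$, the solution of $u_t-u_{xx}+(u^2)_x=0$ with a datum $L(1+|x|)^{-\gamma}$, $L>0$, is bounded by a multiple of $(1+t^\beta+|x|)^{-\gamma}$. We rescale $t$ and $u$, and use the comparison principle and the symmetry $\theta(t,x)\mapsto-\theta(t,-x)$ of \eqref{burgers}. This gives, for $c=b$ and $c=3b$,
\begin{equation}\label{envelope}
|\theta^c(t,x)|\le C(1+t^\beta+|x|)^{-\gamma},\qquad\text{hence}\qquad\|\theta^c(t)\|^2\le Ct^{-\frac{2\gamma-1}{1+\gamma}} .
\end{equation}
Let $\ell:=t^\beta$ and $H_\ell(z):=\ell^{\gamma-1}\int_0^{\ell z}l_iU_0$. Then $|H_\ell(z)|\le C|z|^{1-\gamma}$, and $H_\ell(z)\to\int_0^zu_i^\infty$ locally uniformly. By \eqref{HC}, $t^\alpha\theta^b(t,\ell y)$ is the mean of $(y-z)/b$ with respect to the weight
\[
\exp\Big(-\frac{b\,\ell^{1-\gamma}}{2\mu}\Big(\frac{(y-z)^2}{2b}+H_\ell(z)\Big)\Big)\,dz .
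\]
By Laplace's method, it tends to $V_i(y)$ whenever \eqref{hopflax} has a unique minimizer. By \eqref{envelope} and dominated convergence, the convergence holds in $L^2(\rr)$.

Let $b=0$. The rescaled data $\ell^\gamma l_iU_0(\ell\,\cdot)$ converge to $u_i^\infty$ in $L^1(\rr)+L^2(\rr)$ as $\ell\to\infty$. Taking $\ell=\sqrt t$, we get
\[
\|\theta^0(t)\|\le Ct^{-\frac{2\gamma-1}4},\qquad\|\theta^0(t)-\theta_i^\infty(t)\|=o\big(t^{-\frac{2\gamma-1}4}\big).
\]
If $l_iU_0\in L^1(\rr)$, then also $\|\theta^0(t)\|\le Ct^{-1/4}$.

Since $\frac{2\gamma-1}2<\frac{2\gamma-1}{1+\gamma}<\frac12$, parts (a) and (b) follow from Theorem~\ref{thm.main}, with $\sigma(t)=Ct^{-\frac{2\gamma-1}{1+\gamma}}$ and $\sigma(t)=Ct^{-\frac{2\gamma-1}2}$, respectively.

For (c), let again $\ell=t^\beta$. Laplace's method shows that, for every $c>0$ and locally uniformly in $y$,
\[
\ell^{\gamma-1}h^c(t,\ell y)\to m_c(y):=\min_z\Big(\frac{(y-z)^2}{2c}+\int_0^zu_i^\infty\Big).
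\]
The limit is continuous in $(c,y)$. By Theorem~\ref{thm.prim}, letting $t\to\infty$ and then $\eta\to0$, we obtain $\ell^{\gamma-1}W(t,\ell y)\to m_b(y)$ locally uniformly. Since $m_b'=V_i$ a.e., differentiating in $y$ gives (c).
\end{proof}

\begin{remark}
The borderline tails $|U_0(x)|\le C(1+|x|)^{-1}$ are also covered by Theorem~\ref{thm.main}. If all the $b_i$ are positive, the comparison argument above and \cite[Theorem~1.3]{DIQ} show that \eqref{hyp.sigma} holds with $\sigma(t)=Ct^{-1/2}\log^{3/2}(2+t)$. Hence $\|U(t)-\cS_tU_0\|=o\big(t^{-1/4}\log^{3/4}t\big)$.
\end{remark}

\end{document}
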